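\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{remark}
\newtheorem{Rmk}[Thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dk}{\,\frac{dk}{(2\pi)^3}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}

\begin{document}
\allowdisplaybreaks

\title{Edwards' formula and screening for Brownian motions\\ with repulsive intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

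\begin{abstract}
We study long Brownian paths on a three-dimensional torus, with total duration $\rho$ per unit volume, whose intersections are penalized with strength $g$. We take the thermodynamic limit first and then let $g\to0$. We prove that the free energy per unit volume is
\[
\tfrac12 g\rho^2+\kappa g\rho-\tfrac{2}{3\pi}(g\rho)^{3/2}+o\big((g\rho)^{3/2}\big),
\]
where the explicit constant $\kappa$ comes from the short-time cutoff. The first term is the Gross--Pitaevskii energy suggested by the large deviation principle for the intersection measure. The third was predicted by Edwards in 1966 and is the polymer counterpart of the Lee--Huang--Yang correction. We also prove screening: under the interacting measure, the density fluctuations converge to a massive Gaussian free field. The main step is a resampling inequality that controls the Dirac interaction at short distances, uniformly in the volume.
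\end{abstract}

\section{Introduction}

Following Edwards \cite{Ed65}, one models a polymer in a good solvent by a Brownian path whose law is tilted against intersections. For two independent paths in dimension three, intersections are counted by the \emph{intersection measure}, formally the product of the two occupation densities. K\"onig and Mukherjee \cite{KM13} established its large deviation principle on bounded domains, and Mori \cite{Mo20} did so on unbounded ones. On the exponential scale, this principle allows one to treat occupation measures as deterministic densities. For repelling paths in a fixed trap, such a replacement leads to variational formulas of Gross--Pitaevskii type, as in the work of Adams, Bru and K\"onig \cite{ABK06a}.

In a polymer solution the volume $V$ grows with the amount of polymer, and fluctuations of the density contribute to the free energy at order $V$. Let $L$ be the total occupation density and $\rho$ its spatial average. By treating $L-\rho$ as a Gaussian field, Edwards \cite{Ed66} arrived at a prediction which, for long chains, reads roughly
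\begin{equation}\label{eq:rough}
-\frac1V\log\E\exp\Big\{-\frac g2\int L(x)^2\,dx\Big\}
\approx \frac{g\rho^2}{2}+\mathrm{const}\cdot g\rho-\frac{2}{3\pi}(g\rho)^{3/2}.
\end{equation}
The first term is the Gross--Pitaevskii energy of a constant density. The second is a self-energy and depends on the regularization. The third is universal, and a large deviation principle cannot detect it. Formally applying $\rho\partial_\rho-1$ gives Edwards' osmotic pressure $\frac12g\rho^2-\frac1{24\pi}(4g\rho)^{3/2}$. The same computation predicts that density correlations are \emph{screened} beyond the length $(g\rho)^{-1/2}$; see \cite[Chapter 5]{DE86}. We prove both predictions, with the thermodynamic limit taken before the weak coupling limit.

The model and the two main theorems are stated in Section \ref{sec:results}, and earlier work is discussed in Section \ref{sec:related}. Section \ref{sec:outline} reduces the theorems to two bounds on the free energy and states the short-distance estimate on which the lower bound rests. That estimate is proved in Section \ref{sec:uv}. Sections \ref{sec:lower} and \ref{sec:upper} contain the lower and the upper bound.

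\subsection{Settings and main results}\label{sec:results}

Let $g,\rho>0$ and let $p,t\ge1$ be integers. Let $\T=(\R/\ell\mathbb Z)^3$ be the torus whose volume $V=\ell^3$ satisfies $pt=\rho V$. Under $\PP$, let $B^{(1)},\dots,B^{(p)}$ be independent Brownian motions on $\T$ of duration $t$, with generator $\frac12\Delta$ and uniform starting points. The sum of their occupation measures is denoted by $L$.

Fix a smooth, even, compactly supported probability density $j$ on $\R^3$ with $\hat j\ge0$, and put $j_\delta=\delta^{-3}j(\cdot/\delta)$. For the occupation measures $\mu,\mu'$ of Brownian paths over different time intervals, or of different paths, set
\[
\alpha(\mu,\mu')=\lim_{\delta\to0}\alpha_\delta(\mu,\mu'),\qquad
\alpha_\delta(\mu,\mu')=\langle\mu,j_\delta*\mu'\rangle .
\]
The limit exists in $L^2(\PP)$ (see Lemma \ref{lem:bridge}). It is the total mass of their intersection measure.

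Cut each path into \emph{segments} of unit duration, and let $\nu_1,\dots,\nu_{pt}$ be their occupation measures. The energy, the free energy and the polymer measure are
\[
H=g\sum_{i<j}\alpha(\nu_i,\nu_j),\qquad
f_{p,t}(g,\rho)=-\frac1V\log\E e^{-H},\qquad
d\mathbb Q=\frac{e^{-H}}{\E e^{-H}}\,d\PP .
\]
Thus every mutual intersection and every self-intersection is penalized, except for those within a single segment, whose amount is infinite.

Fix $c_0\in(0,1)$. Whenever $g\to0$, the density may depend on $g$ in any way such that
\begin{equation}\label{eq:range}
g\log^5(1/g)\le\rho\le g^{-1+c_0}.
\end{equation}
In particular, $\rho$ may be constant. Put $\kappa=4(2\pi)^{-3/2}$.

\begin{Thm}[Edwards' formula]\label{thm:main}
Under \eqref{eq:range},
\[
\lim_{g\to0}\ \limsup_{t\to\infty}\ \sup_{p\ge1}\ (g\rho)^{-3/2}
\Big|f_{p,t}(g,\rho)-\frac{g\rho^2}2-\kappa g\rho+\frac2{3\pi}(g\rho)^{3/2}\Big|=0 .
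\]
\end{Thm}

Let $\xi=(g\rho)^{-1/2}$ and identify $\T$ with $[-\ell/2,\ell/2)^3$. For real $\varphi\in C_c^\infty(\R^3)$ define
\[
\Phi(\varphi)=\frac1{\sqrt{\rho\xi^5}}\int\varphi(x/\xi)\,\big(L(dx)-\rho\,dx\big).
\]

\begin{Thm}[Screening]\label{thm:screen}
Under \eqref{eq:range}, for every such $\varphi$,
\[
\lim_{g\to0}\ \limsup_{t\to\infty}\ \sup_{p\ge1}\
\big|\E_{\mathbb Q}\,e^{i\Phi(\varphi)}-e^{-v(\varphi)/2}\big|=0,
\]
where
\[
v(\varphi)=\int\frac{4|\hat\varphi(k)|^2}{|k|^2+4}\dk
=\iint\varphi(x)\varphi(y)\frac{e^{-2|x-y|}}{\pi|x-y|}\,dx\,dy .
\]
\end{Thm}

Since $\Phi$ is linear, its finite-dimensional distributions converge to those of a massive Gaussian free field. Without the interaction, the covariance would be the massless kernel $1/(\pi|x-y|)$.

\begin{Rmk}
The case $p=1$ is a single self-repelling path that fills the torus. The two ends of \eqref{eq:range} have a meaning. At $\rho\asymp g$ the third term of \eqref{eq:rough} is as large as the first, and at $\rho\asymp1/g$ the length $\xi$ is the size of one segment. We do not treat these borderline regimes, and we do not remove the cutoff at fixed $g$ and $\rho$. The existence of $\lim_{t}f_{p,t}$ is neither used nor claimed.
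\end{Rmk}

\subsection{Related works}\label{sec:related}

Intersection local times and their upper tails are the subject of \cite{LG92,Ch10}. After \cite{KM13,Mo20}, Park \cite{Pa26} extended the large deviation theory of the intersection measure to a translation-invariant compactification. Gibbs measures for mutually interacting paths were studied in \cite{Mu17}, and Gross--Pitaevskii limits for path-repellent Brownian motions in \cite{ABK06a,ABK06b}. These results identify the leading exponential order. They do not concern a positive density of paths in infinite volume.

Gaussian corrections to a large deviation principle are classical for smooth functionals on a fixed space \cite{Bo86,BDT95}. Here the functional is singular, and the number of relevant modes is proportional to $V$. For one path of finite duration, the three-dimensional polymer measure without cutoff was constructed by Westwater \cite{We80} and Bolthausen \cite{Bo93}. For the dense phase of the self-avoiding walk there are qualitative results such as \cite{DKY14}. We know of no earlier proof of \eqref{eq:rough}, or of screening, for interacting Brownian paths.

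The closest rigorous analogues concern other systems. One is the Lee--Huang--Yang formula for the dilute Bose gas \cite{LHY57,YY09,FS20}. Another is Debye--H\"uckel theory for Coulomb gases \cite{BF80,Ke83}.

Our proofs use several standard devices: Kac's moment formula, the dyadic decomposition of self-intersections (see \cite{LG92}), Hoeffding's decomposition \cite{Ho48} and Lindeberg's replacement method. Proposition \ref{prop:resample} compares each variable with its conditional mean given the others. This idea is familiar from Chatterjee's treatment of mean-field equations \cite{Ch07}.

\section{Proof outline}\label{sec:outline}

Put
\[
\eps=g\rho,\qquad n=\sqrt{\rho/g},
\]
and multiply times by $\eps$ and lengths by $\sqrt\eps$. From now on $t,\ell,V,\T,L$ and $\nu_i$ denote the rescaled objects. Segments have duration $\eps$, and
\[
pt=nV,\qquad H=\frac1n\sum_{i<j}\alpha(\nu_i,\nu_j),\qquad
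\Phi(\varphi)=n^{-1/2}\langle L-n,\varphi\rangle .
\]
Condition \eqref{eq:range} implies
\begin{equation}\label{eq:range2}
n\to\infty,\qquad \eps\le n^{-c_0},\qquad \log^2(1/\eps)=o(n).
\end{equation}
All limits are taken as in the theorems: first $t\to\infty$, uniformly in $p$, and then $g\to0$. The symbols $o(1)$ and $o(V)$ refer to this order. In the first limit, $\ell\to\infty$ and $p/V\to0$. Constants $C$ do not depend on $g,\rho,p,t$.

For $\beta>0$ and a random variable $X$, let
\[
\F_\beta(X)=-\beta\log\E e^{-X/\beta}=\inf_Q\big\{\beta\,\mathrm{Ent}(Q\,|\,\PP)+\E_QX\big\}.
\]
This functional is increasing in $X$, and H\"older's inequality gives
\begin{equation}\label{eq:holder}
\F_{\beta+\beta'}(X+X')\ge\F_\beta(X)+\F_{\beta'}(X').
\end{equation}
The function $h(x)=x-\log(1+x)$ on $[0,\infty)$ is convex, increasing and $1$-Lipschitz. It satisfies $h(\theta x)\le\theta^2h(x)$ for $\theta\ge1$, and
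\begin{equation}\label{eq:hint}
\frac12\int h\big(4/|k|^2\big)\dk=\frac2{3\pi}.
\end{equation}

To treat both theorems at once, fix $\varphi$, let $\Psi$ be either $\cos$ or $\sin$, and set
\[
W=\int_\T\Psi\big(\Phi(\varphi_x)\big)\,dx,\qquad \varphi_x=\varphi(\cdot-x).
\]
Write $\overline\Psi(v)$ for the mean of $\Psi$ under the law $N(0,v)$, which is $e^{-v/2}$ or $0$. Finally, put $e_0=n/2+\kappa\eps^{-1/2}-2/(3\pi)$.

\begin{Thm}\label{thm:bounds}
\begin{enumerate}
\item[(i)] For $|\lambda|\le1$,
\[
\F_1(H+\lambda W)\ge V\big(e_0+\lambda\overline\Psi(v(\varphi))-C\lambda^2\big)-o(V),
\]
where $C$ depends only on $\varphi$.
\item[(ii)] $\F_1(H)\le Ve_0+o(V)$.
\end{enumerate}
\end{Thm}

Since $f_{p,t}=\eps^{3/2}\F_1(H)/V$, the case $\lambda=0$ of (i) and part (ii) give Theorem \ref{thm:main}. By Jensen's inequality and the translation invariance of $\mathbb Q$,
\[
\lambda V\,\E_{\mathbb Q}\Psi(\Phi(\varphi))\ge\F_1(H+\lambda W)-\F_1(H)
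\ge V\big(\lambda\overline\Psi(v(\varphi))-C\lambda^2\big)-o(V).
\]
Letting $\lambda$ tend to $0$ from either side gives Theorem \ref{thm:screen}.

We prove (ii) with a trial measure. The proof of (i) has two parts:
\begin{itemize}
\item replace $H$ by the squared norm of a smoothed density fluctuation;
\item bound the exponential moment of this norm by a Gaussian integral.
\end{itemize}
For the first part, fix a small exponent $\eta\in(0,c_0/6)$, to be restricted further in Section \ref{sec:lower}, and set
\[
\Lambda=n^\eta,\qquad r=\Lambda^{-10},\qquad T=1-r^2\Delta,\qquad
T_k=1+r^2|k|^2,\qquad S_r(k)=\frac4{|k|^2T_k^2}.
\]

\begin{Thm}[Short-distance estimate]\label{thm:uv}
There is a decomposition $L=L_0+L'$ into nonnegative random measures with the following property. Let
\[
\cE=\frac1{2n}\big\|T^{-1}(L_0-n)\big\|_2^2+L'(\T).
\]
Then, for fixed $\beta\in(0,1/4)$ and $|\lambda|\le1$,
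\[
\F_1(H+\lambda W)\ge\F_{1-2\beta}(\cE+\lambda W)
+V\Big(\frac n2+\frac\kappa{\sqrt\eps}-\frac12\int S_r(k)\dk\Big)-o(V).
\]
\end{Thm}

\section{Proof of Theorem \ref{thm:uv}: short-distance estimate}\label{sec:uv}

The idea is as follows. Cut the paths into short pieces and write the Dirac kernel as $T^{-2}+(1-T^{-2})$. The first part gives $\cE$ after completing a square. The second is positive semidefinite, and we would like to discard it. This cannot be done directly: the energy contains only pairs of \emph{distinct} pieces, and the missing diagonal terms are infinite.

We therefore replace the occupation measure of each piece by its conditional mean, under the Gibbs measure, given all other pieces. For these means the diagonal terms are small. The replacement costs little as long as one piece feels only a weak potential. To guarantee this, we switch off some interactions, which is allowed in a lower bound because $\alpha\ge0$.

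\subsection{Moment estimates}

Let $q_u$ be the heat kernel on $\T$. Its Fourier series gives
\begin{equation}\label{eq:heat}
\sup_x|q_u(x)-1/V|\le Cu^{-3/2},\qquad u>0.
\end{equation}
A bridge on $\T$ means the projection of a Brownian bridge in $\R^3$.

\begin{Lem}\label{lem:bridge}
Let $\mu,\mu'$ be the occupation measures of two independent bridges of duration $\sigma\le\ell^2$, with arbitrary endpoints, on $\T$ or on $\R^3$. Let $K$ be a smooth even kernel with $|\hat K|\le1$. Then $\E\langle\mu,K*\mu'\rangle^2\le C\sigma$. If also $|\hat K(k)|\le2r^2|k|^2$ with $r^2\le\sigma$, then $\E\langle\mu,K*\mu'\rangle^2\le Cr\sqrt\sigma$.
\end{Lem}

\begin{proof}
By scaling, we may take $\sigma=1$. Let $b$ be a standard bridge. For $s<s'$ and $(t_1,t_2,t_3)=(s,s'-s,1-s')$,
\[
\Var(k\cdot b_s+k'\cdot b_{s'})=t_1t_2|k|^2+t_2t_3|k'|^2+t_1t_3|k+k'|^2 .
\]
One of the $t_i$ is at least $1/3$, and the endpoints only contribute phases. With $A(k)=(1+|k|^2)^{-1}$, it follows that
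\[
|\E\hat\mu(k)\hat\mu(k')|\le C\big(A(k)A(k')+A(k)A(k+k')+A(k')A(k+k')\big).
\]
The same holds for $\mu'$. Since $V^{-1}\sum_kA(k)^2\le C$ and $|\hat K|\le1$,
\begin{equation}\label{eq:fourier}
\E\langle\mu,K*\mu'\rangle^2\le\frac CV\sum_k|\hat K(k)|A(k)^2 .
\end{equation}
On $\R^3$ the sum is replaced by an integral. Both assertions follow.
\end{proof}

Applying \eqref{eq:fourier} to $K=j_\delta-j_{\delta'}$, conditionally on the endpoints, shows that $\alpha_\delta$ converges in $L^2$.

\begin{Lem}\label{lem:potential}
Let $\mu$ be the occupation measure of a Brownian motion on $\T$ of duration $\sigma\le\ell^2$, and let $U=\int_0^\sigma\|q_v*\mu\|_\infty\,dv$. Then $\E U^m\le C_m\sigma^{m/2}$ for every $m\ge1$.
\end{Lem}

\begin{proof}
Take $\sigma=1$ and an integer $m\ge3$. For $v\le1$, Kac's formula and \eqref{eq:heat} give
\[
\E\big(q_v*\mu(x)\big)^m\le C_mv^{-(m-1)/2}\,\E\,q_v*\mu(x).
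\]
Integrating in $x$ yields $\E\|q_v*\mu\|_m^m\le C_mv^{-(m-1)/2}$. Moreover,
\[
\|q_{2v}*\mu\|_\infty\le Cv^{-3/(2m)}\|q_v*\mu\|_m .
\]
Hence the $L^m(\PP)$-norm of $\|q_{2v}*\mu\|_\infty$ is at most $C_mv^{-1/2-1/m}$, which is integrable in $v$.
\end{proof}

\begin{Lem}\label{lem:self}
Consider a Brownian path in $\R^3$ whose duration $u$ is a multiple of $\eps$. Let $I$ be the sum of $\alpha$ over all pairs of its distinct segments, and let $J=1+\log_2(u/\eps)$. Then $\E I=\kappa(u\eps^{-1/2}-u^{1/2})$ and
\[
\Var I\le CJ^2u,\qquad \log\E e^{-a(I-\E I)}\le Ca^2J^2u\quad(a\ge0).
\]
\end{Lem}

\begin{proof}
The mean follows from the identity
\begin{equation}\label{eq:kappa}
\int_0^u\!\!\int_u^\infty(2\pi(s'-s))^{-3/2}\,ds'\,ds=\kappa\sqrt u ,
\end{equation}
used for each segment and for the whole path.

The dyadic decomposition writes $I$ as a sum of at most $J$ levels. Level $l$ is a sum of at most $u/(2^l\eps)$ independent nonnegative variables. Each counts the intersections of two adjacent blocks of at most $2^l$ segments. By Lemma \ref{lem:bridge}, the second moments in one level add up to at most $Cu$. The triangle inequality gives the variance bound.

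For $X\ge0$ we have $\log\E e^{-a(X-\E X)}\le a^2\E X^2/2$. Apply this within each level, and combine the levels by H\"older's inequality with exponent $J$.
\end{proof}

\subsection{A resampling inequality}

Let $(\gamma_a)$ be finitely many independent variables with laws $P_a$. Let $\Theta_a$ be bounded maps into a real Hilbert space, and put
\[
k_{ab}(\gamma,\gamma')=\langle\Theta_a(\gamma),\Theta_b(\gamma')\rangle .
\]
For $a\ne b$, let $v_{ab}(\gamma,\gamma')=v_{ba}(\gamma',\gamma)$ be bounded and nonnegative. The norms $\|k_{ab}\|$ and $\|v_{ab}\|$ are taken in $L^2(P_a\otimes P_b)$; this includes $\|k_{aa}\|$. Given a bounded function $w$ of all the variables, let $Q$ be the probability measure proportional to
\[
\exp\Big\{-\sum_{a<b}v_{ab}(\gamma_a,\gamma_b)-w\Big\}\prod_aP_a(d\gamma_a).
\]

\begin{Prop}\label{prop:resample}
Suppose that, for every $a$ and every configuration,
\begin{equation}\label{eq:weak}
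\sum_{b\ne a}\int v_{ab}(\gamma,\gamma_b)\,P_a(d\gamma)\le\frac14 .
\end{equation}
Suppose also that changing one coordinate changes $w$ by at most $1/4$, and that the mixed second differences of $w$ in any two coordinates are bounded by $\omega\le1$. Then, for an absolute constant $C$,
\[
\E_Q\sum_{a\ne b}k_{ab}(\gamma_a,\gamma_b)\ge
-2\sum_a\|k_{aa}\|-C\sum_{a\ne b}\big(\|v_{ab}\|+\omega\big)\|k_{ab}\| .
\]
\end{Prop}

\begin{proof}
Let $Q_a$ be the conditional law of $\gamma_a$ given the other variables. Define $Q_a^b$ in the same way, but with $v_{ab}$ deleted and with $\gamma_b$ replaced by a fixed value inside $w$. Then $Q_a^b$ does not depend on $\gamma_b$. By \eqref{eq:weak} and Jensen's inequality, both laws have density at most $e^{1/2}\le2$ with respect to $P_a$. Let $m_a$ and $m_a^b$ be the means of $\Theta_a$ under these two laws.

Write $\Theta_a$ for $\Theta_a(\gamma_a)$. We condition first on all variables but $\gamma_a$, and then on all but $\gamma_b$. This gives
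\begin{equation}\label{eq:stein}
\E_Q\langle\Theta_a,\Theta_b\rangle=\E_Q\langle m_a,\Theta_b\rangle
=\E_Q\langle m_a,m_b\rangle+\E_Q\langle m_a-m_a^b,\Theta_b-m_b\rangle .
\end{equation}
For the first term on the right, positivity of $\|\sum_am_a\|^2$ gives
\[
\sum_{a\ne b}\langle m_a,m_b\rangle\ge-\sum_a\iint k_{aa}\,dQ_a\,dQ_a\ge-2\sum_a\|k_{aa}\| .
\]

For the second term, note that $dQ_a/dQ_a^b=e^{-u}/Q_a^b[e^{-u}]$ for a function $u$ with $0\le u\le v_{ab}+\omega$. Since $Q_a^b[u]\le3/2$, the function $D=dQ_a/dQ_a^b-1$ satisfies $|D|\le C(u+Q_a^b[u])$. Given all variables but $\gamma_b$, the conditional mean of the last term in \eqref{eq:stein} is
\[
\iint D(\gamma,\gamma')\Big(k_{ab}(\gamma,\gamma')-\int k_{ab}(\gamma,\cdot)\,dQ_b\Big)\,Q_a^b(d\gamma)\,Q_b(d\gamma').
\]
By the Cauchy--Schwarz inequality and the density bounds, its absolute value is at most $C(\|v_{ab}\|+\omega)\|k_{ab}\|$.
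\end{proof}

\subsection{Completion of the proof}

\paragraph{Step 1: pieces and classes.}
By \eqref{eq:range2} we may choose a multiple $\sigma$ of $\eps$ in $[\Lambda^{-6},2\Lambda^{-6}]$. Put
\[
d=\Lambda\sqrt\sigma\asymp\Lambda^{-2},\qquad N_*=\lceil\Lambda nd^3/\sigma\rceil\asymp\Lambda n .
\]
Cut each path into \emph{pieces} $\gamma_a$ of duration $\sigma$, leaving a remainder of duration less than $\sigma$. There are $M=nV/\sigma-O(p)$ pieces.

Call a piece \emph{good} if its lift to $\R^3$ has diameter at most $d$ and its variable $U$ from Lemma \ref{lem:potential} is at most $\Lambda\sqrt\sigma$. Otherwise call it \emph{bad}. A piece is bad with probability $O(\Lambda^{-m})$ for every $m$, hence with probability $o(n^{-2})$. Let $\mu_a$ be the occupation measure of $\gamma_a$ if the piece is good, and zero if it is bad.

Tile $\T$ by equal cubic cells of side in $[d,2d]$. A cell is \emph{crowded} if more than $N_*$ pieces start in it. The pieces that start in uncrowded cells form the \emph{main class}. In each crowded cell, we divide the pieces that start there into further classes, of sizes between $N_*/2$ and $N_*$, by a fixed rule depending only on their labels. Write $a\sim b$ if $a$ and $b$ are in the same class. Let $L_0$ be the sum of the $\mu_a$ over the main class, and let $L'=L-L_0$.

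Let $I_a$ be the variable of Lemma \ref{lem:self} for the lift of $\gamma_a$, and put
\[
H'=\frac1n\sum_{a<b,\ a\sim b}\alpha(\mu_a,\mu_b),\qquad
H''=\frac1n\sum_{a<b,\ a\sim b}\langle T^{-1}\mu_a,T^{-1}\mu_b\rangle .
\]
Since $\alpha\ge0$, we have $H\ge n^{-1}\sum_aI_a+H'$. By \eqref{eq:holder},
\begin{equation}\label{eq:step1}
\F_1(H+\lambda W)\ge\F_\beta\Big(\frac1n\sum_aI_a\Big)+\F_{1-\beta}(H'+\lambda W).
\end{equation}

\paragraph{Step 2: removing the short-distance part.}
We claim that
\begin{equation}\label{eq:step2}
\F_{1-\beta}(H'+\lambda W)\ge\F_{1-\beta}(H''+\lambda W)-CV\Lambda^{-1/2}.
\end{equation}
Condition on the remainders and on the endpoints of all lifted pieces. This determines the classes and makes the pieces independent bridges. Define $H'_\delta$ and $H''_\delta$ by convolving the two interaction kernels with $j_\delta$, where $\delta$ is small. We apply Proposition \ref{prop:resample} with
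\[
v_{ab}=\frac{1_{\{a\sim b\}}\,\alpha_\delta(\mu_a,\mu_b)}{(1-\beta)n},\qquad
w=\frac{\lambda W}{1-\beta},\qquad
k_{ab}=1_{\{a\sim b\}}\big\langle\mu_a,j_\delta*(1-T^{-2})\mu_b\big\rangle .
\]
The multiplier $\hat j_\delta(k)(1-T_k^{-2})$ is nonnegative. So $k_{ab}$ has the required form, with one copy of $L^2(\T)$ for each class.

The variance parameter of a bridge at time $s$ is $s(\sigma-s)/\sigma\ge\min(s,\sigma-s)/2$. Therefore
\[
\int\alpha_\delta(\mu_a,\mu_b)\,P_a(d\gamma_a)
\le\int_0^\sigma\big\|q_{s(\sigma-s)/\sigma}*\mu_b\big\|_\infty\,ds\le4\Lambda\sqrt\sigma .
\]
Good pieces have diameter at most $d$, so $v_{ab}$ vanishes identically for all but $CN_*$ indices $b$. The sum in \eqref{eq:weak} is thus at most $CN_*\Lambda\sqrt\sigma/n\le C/\Lambda$.

The functions $\Psi'$ and $\Psi''$ are bounded, and $\int|\langle\mu,\varphi_x\rangle|\,dx\le\sigma\|\varphi\|_1$ for every measure $\mu$ of mass $\sigma$. Hence the first differences of $w$ are $O(\sigma n^{-1/2})$, and we may take $\omega=C\sigma^2/n$. So the proposition applies.

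Since $1-T_k^{-2}\le\min(1,2r^2|k|^2)$, Lemma \ref{lem:bridge} gives
\[
\|v_{ab}\|+\omega\le C\sqrt\sigma/n,\qquad \|k_{ab}\|\le C\sigma^{1/4}r^{1/2}.
\]
The kernel of $T^{-2}$ is the periodization of $e^{-|x|/r}/(8\pi r^3)$. If the starting points of $a$ and $b$ are at distance $u\ge3d$, it follows that $|k_{ab}|\le C\sigma^2r^{-3}e^{-u/(7r)}$. Each class has at most $N_*$ pieces per cell, and $d/r\asymp\Lambda^8$. Therefore
\[
\sum_b\|k_{ab}\|\le CN_*\sigma^{1/4}r^{1/2}.
\]
As $N_*\sqrt\sigma/n\le1$, the proposition yields
\[
\E_Q(H'_\delta-H''_\delta)\ge-\frac{CM}n\,\sigma^{1/4}r^{1/2}\ge-CV\Lambda^{-1/2}.
\]
The measure $Q$ is the minimizer in the conditional variational formula for $\F_{1-\beta}(H'_\delta+\lambda W)$. Using it as a competitor for $H''_\delta+\lambda W$ gives the conditional version of \eqref{eq:step2} for the mollified energies. The error does not depend on the conditioning or on $\delta$. We exponentiate, take expectations and let $\delta\to0$, by bounded convergence. This proves \eqref{eq:step2}.

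\paragraph{Step 3: completing the square.}
For a class $G$, put $L_G=\sum_{a\in G}\mu_a$. Then
\[
H''=\frac1{2n}\sum_G\|T^{-1}L_G\|_2^2-\frac1{2n}\sum_a\|T^{-1}\mu_a\|_2^2 .
\]
Since $L_0(\T)=nV-L'(\T)$, the main class contributes
\[
\frac1{2n}\|T^{-1}L_0\|_2^2=\frac1{2n}\|T^{-1}(L_0-n)\|_2^2+\frac{nV}2-L'(\T).
\]
Consider any other class $G$. Its total duration satisfies $M_G\ge\Lambda nd^3/2$. Let $b_G$ be the total duration of its bad pieces. Since $r\ll d$, at least half of the mass of $T^{-1}L_G$ lies in a set of volume $Cd^3$. If $b_G\le M_G/2$, the Cauchy--Schwarz inequality gives
\[
\frac1{2n}\|T^{-1}L_G\|_2^2\ge\frac{M_G^2}{Cnd^3}\ge2M_G .
\]
In all cases, therefore, $G$ contributes at least $2M_G-4b_G$. The mass $L'(\T)$ is at most $\sum_GM_G+\sigma\#\{\text{bad pieces}\}+p\sigma$, the sum being over the classes other than the main one. Altogether,
\begin{equation}\label{eq:step3}
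H''\ge\frac{nV}2+\cE-\sum_aA_a-2p\sigma,\qquad
A_a=\frac1{2n}\|T^{-1}\mu_a\|_2^2+6\sigma1_{\{a\text{ bad}\}}.
\end{equation}

\paragraph{Step 4: terms involving one piece.}
The variables $I_a$ are i.i.d., and so are the $A_a$, because they depend only on increments. Lemma \ref{lem:self} and \eqref{eq:range2} give
\begin{equation}\label{eq:step4a}
\F_\beta\Big(\frac1n\sum_aI_a\Big)\ge V\Big(\frac\kappa{\sqrt\eps}-\frac\kappa{\sqrt\sigma}\Big)-o(V).
\end{equation}
The first summand $A'_a$ of $A_a$ is at most $C\sigma^2r^{-3}/n\le C\Lambda^{18}/n$. Hence, for small $\eta$,
\[
-\F_\beta\Big(-\sum_aA_a\Big)\le M\big(\E A'_a+C_\beta\Lambda^{36}n^{-2}+C_\beta n^{-2}\big)=M\,\E A'_a+o(V).
\]
Dropping the restriction to good pieces and letting $\ell\to\infty$, we obtain
\[
\frac MV\,\E A'_a\le\frac1\sigma\int\Big(\frac{2\sigma}{|k|^2}-\frac{4(1-e^{-\sigma|k|^2/2})}{|k|^4}\Big)T_k^{-2}\dk+o(1).
\]
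Without the factor $T_k^{-2}$, the second fraction integrates to $\kappa\sqrt\sigma$. That factor changes its integral by $O(r)$. Since $r/\sigma\to0$,
\begin{equation}\label{eq:step4b}
\F_\beta\Big(-\sum_aA_a\Big)\ge-V\Big(\frac12\int S_r(k)\dk-\frac\kappa{\sqrt\sigma}\Big)-o(V).
\end{equation}
Now apply \eqref{eq:holder} to \eqref{eq:step3}, and combine the result with \eqref{eq:step1}, \eqref{eq:step2}, \eqref{eq:step4a} and \eqref{eq:step4b}. The terms $\kappa/\sqrt\sigma$ cancel, and Theorem \ref{thm:uv} follows.\qed

\section{Lower bound for the free energy}\label{sec:lower}

For $\theta\in(1,2)$, let $v_\theta=\int4|\hat\varphi(k)|^2(|k|^2+4\theta)^{-1}\dk$.

\begin{Prop}\label{prop:gauss}
For $|\lambda|\le1$, with $C$ depending only on $\varphi$,
\[
\F_{1/\theta}(\cE+\lambda W)\ge
V\Big(\frac12\int S_r(k)\dk-\frac{2\theta}{3\pi}+\lambda\overline\Psi(v_\theta)-C\lambda^2\Big)-o(V).
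\]
\end{Prop}

Theorem \ref{thm:bounds}(i) follows from Theorem \ref{thm:uv} by taking $\theta=1/(1-2\beta)$ and letting $\beta\downarrow0$ last.

\begin{proof}
We represent the Fourier modes of $L$ in large cubes by martingales. In each cube, either the energy is very large, or the quadratic variation is almost deterministic.

Tile $\T$ by equal cubes $\Omega$ of side $R\in[r^{-10},2r^{-10}]$. Write $\cE=\sum\cE_\Omega$ and $W=\sum W_\Omega$ by restricting the spatial integrals and $L'$ to each cube. For $w\in C_c^\infty(\Omega)$ we have $\langle L_0-n,w\rangle=\langle T^{-1}(L_0-n),Tw\rangle$, and so
\begin{equation}\label{eq:dual}
|\langle L-n,w\rangle|\le\sqrt{2n\cE_\Omega}\,\|Tw\|_2+\cE_\Omega\|w\|_\infty .
\end{equation}
Call a quantity \emph{moderate} if it is $O(\Lambda^C)$ with an absolute exponent $C$. We choose $\eta$ so small that each of the finitely many moderate quantities below is $O(n^{1/100})$.

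\paragraph{Step 1: test functions.}
Fix $\Omega$. Let $e_k$, $k\in(2\pi/R)\mathbb Z^3$, be the real trigonometric orthonormal basis of $L^2(\Omega)$. Thus $e_k$ and $e_{-k}$ are a cosine and a sine of frequency $k$. Put
\[
\cK_0=\{k:|k|\le r^{-2}\},\qquad \cK=\{k\in\cK_0:|k|\ge r\}.
\]
These sets have moderate size. Choose $\chi\in C_c^\infty(\Omega)$ with $0\le\chi\le1$, with $\chi=1$ at distance at least $\sqrt R$ from $\partial\Omega$, and with $|\nabla^m\chi|\le C_mR^{-m/2}$. Set
\[
w_k=\frac{\chi e_k}{T_k}\quad(k\in\cK_0),\qquad
u_k=\frac{\chi e_k}{|k|^2T_k}\quad(k\in\cK).
\]
For a unit vector $c$, the function $\sum_{\cK}c_ke_k/(|k|^2T_k)$ and its derivatives up to order three have $L^2$-norm at most $Cr^{-2}$. Each derivative of $\chi$ contributes a factor $CR^{-1/2}\le Cr^5$. Hence, with $\delta_r=Cr^3$,
\begin{equation}\label{eq:comm}
\Big\|T\sum_{\cK_0}c_kw_k\Big\|_2\le1+\delta_r,\qquad
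\Big\|T\sum_{\cK}c_k(w_k+\Delta u_k)\Big\|_2\le\delta_r .
\end{equation}
The supremum norms of these functions and of their first few derivatives are moderate.

Define vectors $Z=(Z_k)_{k\in\cK_0}$ and $Y=(Y_k)_{k\in\cK}$ by
\[
Z_k=n^{-1/2}\langle L-n,w_k\rangle,\qquad
Y_k=2n^{-1/2}\sum_{i=1}^p\int_0^t\nabla u_k(B_s^{(i)})\cdot dB_s^{(i)} .
\]
If the paths are run one after another, $Y$ is the terminal value of a continuous martingale $Y(s)$. The martingales of different cubes have zero covariation, because their test functions have disjoint supports.

At most $2p$ cubes contain an endpoint of a path. Call these \emph{exceptional}. In every other cube, It\^o's formula gives $Y_k=-n^{-1/2}\langle L-n,\Delta u_k\rangle$.

\paragraph{Step 2: cubes with small energy.}
Suppose that $\Omega$ is not exceptional and that $\cE_\Omega\le n^{1/4}$. Split $Z$ into $Z_\cK$ and the remaining coordinates $Z^0$. By \eqref{eq:dual} and \eqref{eq:comm},
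\begin{equation}\label{eq:ZY}
|Z|\le(1+\delta_r)\sqrt{2\cE_\Omega}+n^{-1/5},\qquad
|Z_\cK-Y|\le\delta_r\sqrt{2\cE_\Omega}+n^{-1/5}.
\end{equation}
Let $\zeta=n^{-1/4}$, and define the deterministic matrix
\[
\Sigma_{kk'}=4\int\nabla u_k\cdot\nabla u_{k'}\,dx+2\zeta1_{\{k=k'\}}.
\]
The terminal quadratic variation of $Y$ is $\langle Y\rangle_{kk'}=4n^{-1}\langle L,\nabla u_k\cdot\nabla u_{k'}\rangle$. By \eqref{eq:dual}, it differs from $\Sigma-2\zeta$, in operator norm, by at most a moderate multiple of $n^{-3/8}$. Thus
\begin{equation}\label{eq:qv}
\zeta\le\Sigma-\langle Y\rangle\le3\zeta
\end{equation}
in the sense of quadratic forms.

Next we express $W_\Omega$ through $Y$. Let $\Omega'$ be the set of points of $\Omega$ at distance at least $2\sqrt R$ from $\partial\Omega$. For $x\in\Omega'$, put $c_k(x)=T_k\langle\varphi_x,e_k\rangle$. Since $\varphi_x=\chi\varphi_x$ and $\hat\varphi$ decays rapidly, the function $\varphi_x-\sum_{\cK_0}c_k(x)w_k$ has $C^2$-norm $O(r^m)$ for every $m$. By \eqref{eq:dual},
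\[
\Phi(\varphi_x)=c(x)\cdot Z+o(1).
\]
Parseval's identity and the boundedness of $T_k\hat\varphi(k)$ give
\begin{equation}\label{eq:bessel}
\int_{\Omega'}(c(x)\cdot z)^2\,dx\le C|z|^2 .
\end{equation}
Hence $\cW(z)=\int_{\Omega'}\Psi(c(x)\cdot z)\,dx$ has Lipschitz constant at most $CR^{3/2}$, and $W_\Omega=\cW(Z)+o(R^3)$. We extend vectors indexed by $\cK$ by zero. Then \eqref{eq:ZY} gives
\[
|W_\Omega-\cW(Y)|\le CR^{3/2}\big(|Z^0|+\delta_r\sqrt{\cE_\Omega}\big)+o(R^3)
\]
and
\[
(1-\delta_r)\cE_\Omega\ge\tfrac12(1-5\delta_r)\big(|Y|^2+|Z^0|^2\big)-o(1).
\]
We absorb the two errors in $W_\Omega$ into the term $|Z^0|^2$ and into the unused energy $\delta_r\cE_\Omega$, by completing squares. The result is
\begin{equation}\label{eq:pathwise}
\theta(\cE_\Omega+\lambda W_\Omega)\ge\Pi(Y)-C\lambda^2R^3-o(R^3),
\end{equation}
where
\[
\Pi(y)=\tfrac a2|y|^2+\theta\lambda\cW(y),\qquad a=\theta(1-5\delta_r).
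\]

\paragraph{Step 3: a product of martingales.}
For a positive definite matrix $A$, let $G_A$ be a centered Gaussian vector with covariance $A$. Put $\mathcal U(y,A)=\E e^{-\Pi(y+G_A)}$ and
\[
N_\Omega(s)=\mathcal U\big(Y(s),\Sigma-\langle Y\rangle(s)\big).
\]
We stop this process when the least eigenvalue of $\Sigma-\langle Y\rangle(s)$ reaches $\zeta/2$. By It\^o's formula and the heat equation for $\mathcal U$, it is a bounded positive martingale, and a stochastic integral against $Y$. Its initial value $N_0=\mathcal U(0,\Sigma)$ is the same for all cubes. Write $N_\Omega$ for its terminal value.

For a cube as in Step 2, \eqref{eq:qv} shows that the process is never stopped. Jensen's inequality then gives
\[
\log N_\Omega\ge-\Pi(Y)-C\zeta|\cK|-CR^{3/2}\sqrt{\zeta|\cK|}=-\Pi(Y)-o(1).
\]
Suppose instead that $\cE_\Omega>n^{1/4}$. Then $e^{-\theta(\cE_\Omega+\lambda W_\Omega)}\le N_0$, because $|W_\Omega|$ and $|\log N_0|$ are moderate. Using \eqref{eq:pathwise} in the first case, we find that every cube that is not exceptional satisfies
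\[
e^{-\theta(\cE_\Omega+\lambda W_\Omega)}\le2N_0\,e^{C\lambda^2R^3+o(R^3)}
\Big(\frac12+\frac{N_\Omega}{2N_0}\Big).
\]
For an exceptional cube, the same bound holds with an extra factor that does not depend on $t$ or $p$. These extra factors contribute $e^{o(V)}$ in total.

Since the covariations vanish, $\prod_\Omega\big(\frac12+N_\Omega(s)/(2N_0)\big)$ is a martingale with mean one. Therefore
\begin{equation}\label{eq:product}
\F_{1/\theta}(\cE+\lambda W)\ge\frac V{\theta R^3}(-\log N_0)-C\lambda^2V-o(V).
\end{equation}

\paragraph{Step 4: the Gaussian integral.}
Let $\Gamma=\Sigma(1+a\Sigma)^{-1}$, so that $\Gamma\le2$. Gaussian concentration for the Lipschitz function $\cW$ gives
\begin{align}
-\log N_0&=\tfrac12\log\det(1+a\Sigma)-\log\E e^{-\theta\lambda\cW(G_\Gamma)}\notag\\
&\ge\tfrac12\log\det(1+a\Sigma)+\theta\lambda\,\E\cW(G_\Gamma)-C\lambda^2R^3.\label{eq:N0}
\end{align}
Let $\Sigma^+$ be the diagonal matrix with entries $(1+\delta_r)^2S_r(k)+2\zeta$. The product rule and the bound $|k|\ge r$ show that $\Sigma\le\Sigma^+$.

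The function $|\nabla e_k|^2+|\nabla e_{-k}|^2$ is constant, and $\chi=1$ on all but a fraction $CR^{-1/2}$ of $\Omega$. Also $\sum_\cK S_r(k)\le CR^3/r$. Hence
\[
\Tr(\Sigma^+-\Sigma)\le Cr^2R^3 .
\]
Replacing $\Sigma$ by $\Sigma^+$ therefore changes the logarithm of the determinant by $o(R^3)$. It follows that
\begin{align*}
\frac1{2\theta R^3}\log\det(1+a\Sigma)
&\ge\frac1{2R^3}\sum_{\cK}\Big((1-5\delta_r)S_r(k)-\theta\,h\big(4/|k|^2\big)\Big)-o(1)\\
&\ge\frac12\int S_r(k)\dk-\frac{2\theta}{3\pi}-o(1).
\end{align*}
In the last line we used \eqref{eq:hint} and the following bounds. The integral of $S_r$ is $O(1/r)$. Its part outside $r\le|k|\le r^{-2}$ is $O(r)$. The relative error of the Riemann sum is $O(1/(rR))$.

Finally, let $\Gamma^+=\Sigma^+(1+a\Sigma^+)^{-1}$. Then $\Gamma\le\Gamma^+$ and $\Tr(\Gamma^+-\Gamma)\le\Tr(\Sigma^+-\Sigma)=o(R^3)$. By \eqref{eq:bessel},
\[
\int_{\Omega'}c(x)\cdot(\Gamma^+-\Gamma)c(x)\,dx=o(R^3).
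\]
For every $x\in\Omega'$,
\[
c(x)\cdot\Gamma^+c(x)=R^{-3}\sum_\cK T_k^2|\hat\varphi(k)|^2\,\Gamma^+_{kk}\longrightarrow v_\theta .
\]
Since $\overline\Psi$ is Lipschitz, $\E\cW(G_\Gamma)=R^3(\overline\Psi(v_\theta)+o(1))$. Inserting these estimates into \eqref{eq:N0} and \eqref{eq:product} proves the proposition.
\end{proof}

\section{Upper bound for the free energy}\label{sec:upper}

We now prove Theorem \ref{thm:bounds}(ii). The trial measure leaves the law of a coarse skeleton of the paths unchanged. It suppresses finitely many Fourier modes of the bridges in each cube.

Fix $\tau,R,A\ge1$ and $0<k_0<k_1$. In Steps 1--3, constants may depend on these parameters. We adjust $\tau$ by at most $\eps$ so that it is a multiple of $\eps$, and $R$ by $o(1)$ so that cubes of side $R$ tile $\T$.

\paragraph{Step 1: the mean energy.}
As $\ell\to\infty$, we have $q_u(0)-1/V\to(2\pi u)^{-3/2}$. By \eqref{eq:heat}, dominated convergence and \eqref{eq:kappa},
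\begin{equation}\label{eq:mean}
\E H\le\frac1n\Big(\frac{(pt)^2}{2V}+pt\Big(\frac\kappa{\sqrt\eps}+o(1)\Big)\Big)
=V\Big(\frac n2+\frac\kappa{\sqrt\eps}\Big)+o(V).
\end{equation}

Cut each path into pieces $\gamma_a$ of duration $\tau$, the last one possibly shorter. In this section, $\mu_a$ is the whole occupation measure of $\gamma_a$. Let $\cS$ be generated by the endpoints of the lifted pieces. Given $\cS$, the pieces are independent bridges.

For a function $X$ of the pieces, the first two components of its conditional Hoeffding decomposition are
\[
X_a=\E[X\,|\,\cS,\gamma_a]-\E[X\,|\,\cS],\qquad
X_{ab}=\E[X\,|\,\cS,\gamma_a,\gamma_b]-X_a-X_b-\E[X\,|\,\cS].
\]
The energy $H$ has no components of higher order. We claim that
\begin{equation}\label{eq:Hcomp}
\sum_{a<b}\E|H_{ab}|\le CnV,\qquad
\E|H_a|=o(1)\ \text{ uniformly over pieces of full duration}.
\end{equation}
For the first bound, use $\E|H_{ab}|\le4n^{-1}\E\alpha(\mu_a,\mu_b)$ and compute as in \eqref{eq:mean}.

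For the second, it suffices to show that the terms of $H$ involving $\gamma_a$ add up to a constant plus $o(1)$ in $L^1$. For the interactions inside $\gamma_a$, this follows from Lemma \ref{lem:self} and \eqref{eq:range2}. Indeed, the additional intersections created by projecting to $\T$ have mean tending to zero as $\ell\to\infty$.

For the interactions with other pieces, condition on $\gamma_a$ and put $\nu=\mu_a-\tau/V$. By \eqref{eq:heat},
\[
K:=\sup_{u>0}\Big\|\int_0^uq_v*\nu\,dv\Big\|_\infty\le C+\int_0^1\|q_v*\mu_a\|_\infty\,dv .
\]
By Lemma \ref{lem:potential}, $\E K^2\le C$. The rest of the system consists of two Brownian motions issued from the ends of $\gamma_a$, and of $p-1$ stationary ones. They are all conditionally independent.

Consider one of them, of duration $u$ and with occupation measure $\mu$, and let $D=\alpha(\mu_a,\mu)-\tau u/V$. Kac's formula, applied after mollification, gives
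\[
\E[D^2\,|\,\gamma_a]\le2K\big(2\tau u/V+K\big).
\]
For a stationary motion, $D$ is centered and the last $K$ can be omitted. Summing over the motions, we get
\[
\E\Big(\sum_{b\ne a}\alpha(\mu_a,\mu_b)-n\tau\Big)^2\le Cn .
\]
Dividing by $n^2$ completes the proof of \eqref{eq:Hcomp}.

\paragraph{Step 2: the trial measure.}
For a cube $\Omega$, write $a\in\Omega$ if $\gamma_a$ has full duration and starts in $\Omega$. Let $M_\Omega$ be the number of such pieces. By \eqref{eq:heat}, $\E M_\Omega^2\le Cn^2$, with $C$ independent of $A$. Call $\Omega$ \emph{active} if $M_\Omega\le An$.

Take the basis $e_k$ of Section \ref{sec:lower}, extended by zero outside $\Omega$, and keep the indices with $k_0\le|k|\le k_1$. For $a\in\Omega$, define
\[
y_a=n^{-1/2}\big(\langle\mu_a,e_k\rangle-\E[\langle\mu_a,e_k\rangle\,|\,\cS]\big)_k,\qquad
y=\sum_{a\in\Omega}y_a,\qquad \Gamma=\mathrm{Cov}(y\,|\,\cS).
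\]
These vectors have bounded dimension, and $|y_a|\le Cn^{-1/2}$. With $F(z)=e^{-|z|^2/2}$, put $\Xi^\Omega=F(y)/\E[F(y)\,|\,\cS]$ for active cubes and $\Xi^\Omega=1$ for the others. The trial measure is $\Xi\,\PP$, where $\Xi=\prod_\Omega\Xi^\Omega$.

In an active cube, $\Gamma$ is bounded. Let $u$ be a function whose derivatives up to order three are bounded. Lindeberg's replacement argument gives
\[
\E[u(y)\,|\,\cS]=\E u(G_\Gamma)+O(n^{-1/2}),
\]
and this remains true if one or two summands are removed from $y$. We also have
\[
\E F(z+G_\Gamma)=\det(1+\Gamma)^{-1/2}\exp\{-\tfrac12z\cdot(1+\Gamma)^{-1}z\}.
\]
It follows that
\begin{equation}\label{eq:entropy}
\E[\Xi^\Omega\log\Xi^\Omega\,|\,\cS]
=\tfrac12\log\det(1+\Gamma)-\tfrac12\Tr\big((1+\Gamma)^{-1}\Gamma\big)+O(n^{-1/2}).
\end{equation}
Now expand $F$ to second order in $y_a$ and $y_b$, and use $\E\nabla F(G_\Gamma)=0$. For distinct $a,b$ in the same active cube we obtain, uniformly in the paths,
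\begin{equation}\label{eq:Xicomp}
\Xi_a=O(n^{-1}),\qquad \Xi_{ab}=-y_a\cdot(1+\Gamma)^{-1}y_b+O(n^{-3/2}).
\end{equation}
For pieces in different active cubes, $\Xi_{ab}=\Xi_a\Xi_b=O(n^{-2})$. Components involving any other piece vanish.

\paragraph{Step 3: the energy of the trial measure.}
The Hoeffding components are orthogonal, so
\[
\E[\Xi H]-\E H=\sum_a\E[\Xi_aH_a]+\sum_{a<b}\E[\Xi_{ab}H_{ab}].
\]
There are at most $nV$ pieces of full duration. By \eqref{eq:Hcomp} and \eqref{eq:Xicomp}, the first sum is $o(V)$, and the error terms in the second add up to $O(Vn^{-1/2})$.

It remains to treat the leading term of $\Xi_{ab}$ in an active cube. Put $z_a^k=\E[(y_a)_k\,\mu_a\,|\,\cS]$. This signed measure is dominated by $Cn^{-1/2}\E[\mu_a\,|\,\cS]$, and the Fourier transform of $\E[\mu_a\,|\,\cS]$ is bounded by $C/(1+|k|^2)$. So $z_a^k$ is a function with $\|z_a^k\|_2^2\le C/n$.

Since the $y_a$ are centered, the conditional contribution of the cube is
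\[
-\frac1n\sum_{a<b}\sum_{k,k'}\big((1+\Gamma)^{-1}\big)_{kk'}\langle z_a^k,z_b^{k'}\rangle
=-\frac1{2n}\sum_{k,k'}\big((1+\Gamma)^{-1}\big)_{kk'}\langle z^k,z^{k'}\rangle+O(n^{-1}),
\]
where $z^k=\sum_{a\in\Omega}z_a^k$. We have $\langle z^k,e_{k'}\rangle=\sqrt n\,\Gamma_{kk'}$. By Bessel's inequality, the Gram matrix of the $z^k$ is at least $n\Gamma^2$. The contribution is therefore at most
\[
-\tfrac12\Tr\big((1+\Gamma)^{-1}\Gamma^2\big)+O(n^{-1}).
\]
Adding \eqref{eq:entropy} gives $-\frac12\Tr h(\Gamma)+O(n^{-1/2})$. All cubes have the same law, so the variational formula yields
\begin{equation}\label{eq:trial}
\F_1(H)\le\E H-\frac V{2R^3}\,\E\big[1_{\{\Omega\text{ active}\}}\Tr h(\Gamma)\big]+o(V).
\end{equation}

\paragraph{Step 4: removing the parameters.}
By convexity, $\Tr h(\Gamma)\ge\sum_kh(\Gamma_{kk})$. Moreover,
\[
\E\big[\Gamma_{kk}1_{\{\Omega\text{ not active}\}}\big]\le\frac Cn\,\E\big[M_\Omega1_{\{M_\Omega>An\}}\big]\le\frac CA,
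\]
with $C$ independent of $A$. By Jensen's inequality, the expectation in \eqref{eq:trial} is at least
\[
\sum_kh(\bar\Gamma_k)-\frac CA,\qquad
\bar\Gamma_k=\tfrac12\E\big(\Gamma_{kk}+\Gamma_{-k,-k}\big).
\]
The starting point of each piece is uniform on $\T$. Hence, for a Brownian motion $B$ in $\R^3$,
\[
\bar\Gamma_k=\frac1{\tau R^3}\int_\Omega\E_x\Var\Big(\int_0^\tau1_\Omega(B_s)e^{ik\cdot B_s}\,ds\ \Big|\ B_\tau\Big)dx+o(1).
\]
As $R\to\infty$, the first term converges, uniformly in $k$, to
\[
s_\tau(k)=\frac1\tau\,\E\Var\Big(\int_0^\tau e^{ik\cdot B_s}\,ds\ \Big|\ B_\tau\Big).
\]
The integral inside has second absolute moment $4\tau/|k|^2+O(|k|^{-4})$. Its conditional mean has modulus at most
\[
\int_0^\tau e^{-|k|^2s(\tau-s)/(2\tau)}\,ds\le8/|k|^2 .
\]
So $s_\tau(k)\to4/|k|^2$ as $\tau\to\infty$, uniformly for $|k|\ge k_0$.

After the limits $t\to\infty$ and $g\to0$, we let $A\to\infty$, then $R\to\infty$, then $\tau\to\infty$, and finally $k_0\to0$ and $k_1\to\infty$. By \eqref{eq:trial}, \eqref{eq:mean} and \eqref{eq:hint},
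\[
\F_1(H)\le V\Big(\frac n2+\frac\kappa{\sqrt\eps}-\frac2{3\pi}\Big)+o(V).
\]
This proves Theorem \ref{thm:bounds}(ii), and with it Theorems \ref{thm:main} and \ref{thm:screen}.\qed

\end{document}
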